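# KMS States, Long-Range Quantum Spin Chains, and the Absence of Phase Transitions

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We prove that a quantum spin chain whose surface energy grows more slowly than the logarithm has exactly one KMS state at each temperature, and that this state depends analytically on the temperature. In the translation invariant case the pressure is analytic as well. For pair interactions the hypothesis reads $\sum_{r\le L}r|J(r)|=o(\log L)$, and it cannot be relaxed to $O(\log L)$. For exponentially decaying interactions, the non-commutative Hölder potentials, we also obtain exponential decay of correlations at every temperature.

**CONTENTS**

1. Introduction
2. Interactions and their dynamics
3. Removing bonds
4. Decay of correlations and uniqueness of KMS states
5. From imaginary to real time
6. Cutting blocks in two
7. A polymer expansion
8. Analyticity
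9. Hölder potentials
10. Phase transitions

## 1. Introduction

The *surface energy* of an interval in a spin chain is the total strength of the interactions linking it to its complement. A heuristic argument of Thouless [T] compares this energy with the entropy $\log L$ of a domain wall in an interval of length $L$. It suggests that no phase transition can occur when the surface energy is $o(\log L)$. Our goal is to prove this for quantum chains, with no assumption of commutativity, symmetry or translation invariance. Many-body terms are allowed, with an exponential weight on the number of sites (2.1).

We will show that at every inverse temperature $\beta>0$ such a chain has a unique KMS state (4.5). Its partition functions have no zeros in a complex neighborhood independent of the volume (8.1). Consequently the KMS state is analytic in $\beta$, and so is the pressure in the translation invariant case (8.2). If the interaction decays exponentially, then so do the correlations (9.1). The Ising model with couplings $r^{-2}$ shows that $o(\log L)$ is the right threshold.

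Our starting point is the work of Exel and Lopes [EL, Section 9], who derive uniqueness of KMS states for gauge actions from the Ruelle–Perron–Frobenius Theorem. For the full shift their C\*-algebra is that of a spin chain and their Hamiltonians are diagonal. In (9.2) we allow an arbitrary self-adjoint Hölder element of that algebra as the potential.

For classical chains of bounded surface energy, uniqueness is due to Ruelle [R], and analyticity to Dobrushin [Do] and Cassandro and Olivieri [CO]. For classical uniqueness at the logarithmic scale see [Be] and, for ferromagnets, [ACCN].

For quantum chains Araki [A1] proved analyticity and exponential decay of correlations when the range is finite; see [M] for the associated transfer operator. Araki [A3], Kishimoto [K] and Sakai [S] proved uniqueness when the surface energy is bounded. Pérez-García and Pérez-Hernández [PP] extended the method of [A1] to exponential tails above a threshold temperature, leaving open whether a transition occurs below it. Kimura and Kuwahara [KK] obtained decay of correlations at all temperatures for couplings $r^{-s}$ with $s>2$, with a stretched exponential bound in the case of exponential tails. As far as we know, analyticity at all temperatures was open even for exponentially decaying quantum interactions, and so was uniqueness at the threshold considered here.

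We borrow several tools. Section 3 rests on Hastings' quantum belief propagation [H], [EO]. Repeated attempts at cutting a chain appear in work of Kato and Brandão [KB]. Expressing a covariance through two copies of the system is a familiar device (see [KGKRE], [KK]), and so is the comparison with long-range percolation and renewal processes [ACCN], [Be]. Section 5 is a variant of Araki's multiple three-lines argument [A2].

Two steps are particular to this paper. The first is a measurement which attempts to remove many overlapping bonds at once, and which takes the place of the classical random cluster representation. The second is a bound on imaginary-time correlations in which the small factors gained at different places *multiply*. Its proof uses only real-time dynamics, which is why no threshold temperature appears.

## 2. Interactions and their dynamics

Let $A=\bigotimes_{x\in\mathbf Z}M_d(\mathbf C)$, and let $A_X$ be the subalgebra attached to $X\subseteq \mathbf Z$. A *bond* is a nonempty finite subset of $\mathbf Z$. It *crosses* a set $I$ if it meets both $I$ and its complement. An *interaction* $\Psi$ assigns to each bond $Z$ an element $\Psi(Z)\in A_Z$, not necessarily self-adjoint. Fixing $\gamma\in(0,1]$, we put
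$$
H_\Lambda(\Psi)=\sum_{Z\subseteq\Lambda}\Psi(Z),\qquad 
\|\Psi\|=\sup_x\sum_{Z\ni x}e^{\gamma|Z|}\|\Psi(Z)\|.
$$

**2.1. Definition.** Given a self-adjoint interaction $\Phi$, let
$$
\tau(r)=\sup_x\sum_{Z\ni x,\ \operatorname{diam}Z\ge r}e^{\gamma|Z|}\|\Phi(Z)\|,\qquad W(L)=2\sum_{1\le r\le L}\tau(r).
$$
We will call $\Phi$ *sublogarithmic* if, for some $\gamma$, one has $\|\Phi\|<\infty$ and $W(L)=o(\log L)$.

For example, suppose that $\Phi$ consists of uniformly bounded one-site terms and of pair terms with $\|\Phi(\{x,y\})\|\le J(|x-y|)$. Then $W(L)\le C\sum_r\min\{r,L\}J(r)$. Splitting the range $r>L$ dyadically, we see that $\Phi$ is sublogarithmic as soon as $\sum_{r\le L}rJ(r)=o(\log L)$. This includes every $J(r)=o(r^{-2})$.

From now on we fix a sublogarithmic $\Phi$ and a corresponding $\gamma$. Since $\beta\Phi$ is also sublogarithmic, all proofs will be carried out at $\beta=1$. The letters $C$ and $c$ stand for positive constants depending only on $\gamma$ and on the function $\tau$. They remain valid if terms of $\Phi$ are deleted.

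A bond crossing an interval $I$ contains a point of $I$, at some distance $r$ from the complement, and then has diameter at least $r$. Hence
$$
\sum_{Z\text{ crosses }I}e^{\gamma|Z|}\|\Phi(Z)\|\le W(|I|). \tag{2.2}
$$
Since $\tau$ is nonincreasing and $W(L)=o(\log L)$, we also have
$$
\tau(r)\le Cr^{-3/4}\quad (r\ge1),\qquad \liminf_{r\to\infty,\ r\in\mathbf N}r\tau(r)=0. \tag{2.3}
$$

A self-adjoint interaction of finite norm generates a dynamics $\alpha_t=\lim_\Lambda \operatorname{Ad}e^{itH_\Lambda}$, and limit points of its finite-volume Gibbs states are KMS states [BR, Section 6.2].

Put $\varphi(Z)=2\|\Phi(Z)\|$. A self-adjoint interaction, on a chain of matrix algebras of any size, will be called *subordinate* if its term on each $Z$ has norm at most $\varphi(Z)$. We need the Lieb–Robinson bound in the following form.

**2.4. Lemma.** *There are $v\ge1$ and symmetric nonnegative matrices $G_t$, increasing in $t\geq0$, such that*
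$$
\sum_y G_t(x,y)(1+|x-y|)^{1/2}\le e^{vt}
$$
*for all $x$, and such that the following holds. If $\alpha$ is a composition of evolutions by subordinate interactions, of total duration at most $t$, then*
$$
\|[\alpha(a)\otimes 1,b]\|\le 2\|a\|\,\|b\|\,G_t(X,Y),\qquad a\in A_X,\ b\in A_Y\otimes M_k(\mathbf C),
$$
*where $G_t(X,Y)=\sum_{x\in X,\,y\in Y}G_t(x,y)$.*

*Proof.* Fix $b$ and let $F(X,t)$ be the supremum of the left hand side over $\|a\|\le1$. The basic Lieb–Robinson inequality, valid for time-dependent interactions [NSY, Section 3], is
$$
F(X,t)\le F(X,0)+2\sum_{Z\cap X\ne\emptyset}\varphi(Z)\int_0^tF(Z,s)\,ds .
$$
Since $F(X,0)\le2\|b\|\,|X\cap Y|$, iteration gives the commutator bound with $G_t=e^{2tM}$, where $M(x,y)=\sum_{Z\ni x,y}\varphi(Z)$. By (2.3) and summation by parts, $\sup_x\sum_yM(x,y)(1+|x-y|)^{1/2}$ is finite. This weighted matrix norm is submultiplicative, which gives the first assertion. $\square$

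## 3. Removing bonds

In this section we will describe a measurement with two outcomes, one of which deletes a given term from the Hamiltonian. For an operator $k$ and a functional $\psi$ we write $k\cdot\psi=\psi(k^*\,\cdot\,k)$.

Let $\alpha$ be a strongly continuous dynamics on a unital C\*-algebra, and let $V$ be self-adjoint with $\|V\|\le\lambda$, where $\lambda>0$. Let $\alpha^s$ be the dynamics obtained by adding $-sV$ to the Hamiltonian. The function
$$
f(t)=\frac2\pi\log\coth\frac{\pi|t|}2
$$
is a probability density, is $O(e^{-\pi|t|})$ at infinity, and has Fourier transform $\hat f(\nu)=\tanh(\nu/2)/(\nu/2)$. Define
$$
\tilde V_s=\int f(t)\,\alpha^s_t(V)\,dt,\qquad \frac{d\eta_s}{ds}=\tfrac12(\tilde V_s-2\lambda)\eta_s,\qquad \eta_0=1,\qquad \eta=\eta_1 .
$$

**3.1. Proposition.** (see [H], [EO]) *One has $e^{-3\lambda}\le\eta^*\eta\le e^{-\lambda}$. If $\psi$ is a positive KMS functional for $\alpha$, then $\eta\cdot\psi$ is one for $\alpha^1$.*

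*Proof.* The first assertion follows from $-3\lambda\le\tilde V_s-2\lambda\le-\lambda$.

Araki's perturbation theory ([A2], [BR, Section 5.4.1]) provides unnormalized KMS functionals $\psi_s$ for $\alpha^s$, with $\psi_0=\psi$ and
$$
\frac d{ds}\psi_s(a)=\int_0^1\psi_s\big(a\,\alpha^s_{iu}(V)\big)\,du .
$$
The integrand denotes the analytic continuation given by the KMS condition. By the spectral theorem and the identity $\int_0^1e^{-u\nu}du=\frac12(1+e^{-\nu})\hat f(\nu)$, the right hand side equals $\frac12\psi_s(a\tilde V_s+\tilde V_sa)$. The functionals $e^{2\lambda s}\,\eta_s\cdot\psi$ solve the same linear differential equation, so they coincide with the $\psi_s$. $\square$

Put $k^0=\eta$ and $k^1=(1-\eta^*\eta)^{1/2}$, and define
$$
T\psi=(k^0\cdot\psi,\ k^1\cdot\psi).
$$
The norm of a family of functionals will always be the sum of the norms of its members. With this convention $T$ is a contraction, being the transpose of a unital completely positive map.

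**3.2. Lemma.**

(i) *For every $b$ and $i=0,1$ one has $\|k^i\|\,\|[k^i,b]\|\le\sup_s\|[\tilde V_s,b]\|$.*

(ii) *If $\tilde V_s'$, $\eta'$, $T'$ are built from the same $V$ and $\lambda$ but from another dynamics, then $\|\eta-\eta'\|$ and $\|T-T'\|$ are at most $3\sup_s\|\tilde V_s-\tilde V'_s\|$.*

*Proof.* Call the two suprema $x$ and $y$. The propagators of the equation defining $\eta$ are contractions. Duhamel's formula therefore gives $\|[\eta,b]\|,\|[\eta^*,b]\|\le x/2$ and $\|\eta-\eta'\|\le y/2$.

With $p=1-e^{-\lambda}$ we have $p\le(k^1)^2\le3p$. By the integral formula for the square root, taking square roots of operators bounded below by $p$ multiplies the norms of differences and of commutators by at most $1/(2\sqrt p)$. Hence $\|[k^1,b]\|\le x/(2\sqrt p)$ and $\|k^1-k'^1\|\le y/(2\sqrt p)$. Since $\|k^1\|,\|k'^1\|\le\sqrt{3p}$, both statements follow. $\square$

Observe that these estimates do not deteriorate when $\lambda$ is very large or very small.

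## 4. Decay of correlations and uniqueness of KMS states

Throughout this section $\omega$ will be an arbitrary KMS state for $\Phi$. We view $\hat A=A\otimes A$ as a chain with two spins at each site. Then $\Omega=\omega\otimes\omega$ is a KMS state for the subordinate interaction
$$
\hat\Phi(Z)=\Phi(Z)\otimes1+1\otimes\Phi(Z).
$$
For a finite set $I$, let $\theta_I$ be the automorphism of $\hat A$ exchanging the two spins at every site of $I$.

Let $D$ be large and put
$$
m=\lfloor D^{1/(100v)}\rfloor,\qquad r=D^{1/4},\qquad \Delta=\lfloor D^{1/2}\rfloor .
$$
Fix a nonempty set $X$ with $|X|\le m^{1/4}$, and let $Y=\{y:\operatorname{dist}(y,X)\ge D\}$. Partition $\mathbf Z$ into intervals of length $\Delta$, called *cells*. Since $|X|(4r+1)<\Delta$, we may do so in such a way that every boundary between cells is at distance more than $2r$ from $X$.

A cell is *near* if it is at most $m$ cells away from a cell meeting $X$. There are at most $m^2$ near cells, and they do not meet $Y$. Let $\mathcal I$ be the family of intervals which are unions of near cells, so that $|\mathcal I|\le m^4$.

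A bond $Z$ with $\varphi(Z)>0$ is *active* if it crosses a member of $\mathcal I$. By (2.2),
$$
\sum_{Z\text{ active}}|Z|\varphi(Z)\le 2\gamma^{-1}m^2W(\Delta)\le m^3 .
$$
Two active bonds are declared equivalent if they cross the same members of $\mathcal I$. There are finitely many classes $g$. To each of them we apply Section 3, with the dynamics of $\hat\Phi$ and with
$$
V_g=\sum_{Z\in g}\hat\Phi(Z),\qquad\lambda_g=\sum_{Z\in g}\varphi(Z).
$$
This gives $\eta_g$, $k_g^i$ and $T_g$.

Applying all of the $T_g$ to $\Omega$, in some fixed order, produces positive functionals $\Omega_\xi$ indexed by the outcomes $\xi=(\xi_g)_g$. The numbers $\Omega_\xi(1)$ form a probability distribution.

We will say that $I\in\mathcal I$ is *isolated* in $\xi$ if $\xi_g=0$ for every class $g$ crossing $I$. An outcome is *good* if each point of $X$ lies in an isolated interval.

**4.1. Lemma.** *For large $D$, the probability that $\xi$ is not good is at most $m^{-1/2}$.*

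*Proof.* By (3.1), whatever the previous outcomes, the conditional probability of $\xi_g=0$ is at least $e^{-3\lambda_g}$. It is therefore enough to treat the percolation model in which each bond $Z$ is open, independently, with probability $1-e^{-3\varphi(Z)}$. In that model an interval is isolated if no open bond crosses it.

Fix $x\in X$. Define the *height* of a site as the distance, counted in cells, from its cell to that of $x$. Let $I_j$ be the interval of sites of height at most $j$. Let $L_j$ be the largest difference of heights within an open bond of minimal height $j$, or zero if there is no such bond. The $L_j$ are independent, and $I_j$ is isolated exactly when the event
$$
\mathcal A_j=\{L_i\le j-i\text{ for }0\le i\le j\}
$$
occurs.

At most two cells have height $j$. Hence $P(L_j<k)\ge e^{-3s_k}$, where
$$
s_1=4W(\Delta),\qquad s_k=4\Delta\,\tau((k-1)\Delta)\quad(k\ge2).
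$$
The $s_k$ decrease to zero. By stochastic domination we may thus assume that the $L_j$ are identically distributed, with $P(L_j<k)=e^{-3s_k}$. Since $s_1+\dots+s_{m+1}\le6W(D)$, we get $P(\mathcal A_j)\ge e^{-18W(D)}$ for $j\le m$.

Let $\mathcal F$ be the event that none of $\mathcal A_0,\dots,\mathcal A_m$ occurs, and let $\mathcal F_j$ be the same event for the shifted sequence $(L_{j+1},L_{j+2},\dots)$. If $j<j'\le m$, then $\mathcal A_{j'}$ excludes $\mathcal F_j$. So the events $\mathcal A_j\cap\mathcal F_j$, for $0\le j\le m$, are disjoint. By independence,
$$
(m+1)\,e^{-18W(D)}P(\mathcal F)\le1 .
$$
As $e^{18W(D)}=D^{o(1)}$, it only remains to sum over $x\in X$. $\square$

The measurements $T_g$ act on overlapping regions, but we will now see that they almost commute. For distinct classes $g,h$ put
$$
c_t(g,h)=2\sum_{Z\in g,\,Z'\in h}\varphi(Z)\varphi(Z')\min\{1,G_t(Z,Z')\},
$$
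and, with an extra symbol $*$,
$$
c_t(g,*)=2\sum_{Z\in g}\varphi(Z)\min\{1,G_t(Z,X\cup Y)\}.
$$
Let $\kappa(g,h)=\int_0^\infty c_t(g,h)e^{-2t}dt$. Let $K$ be the sum of the $\kappa(g,h)$ over all $g$ and all $h\ne g$, including $h=*$.

**4.2. Lemma.** *One has $K\le Cm^{-6}$. Moreover:*

(i) *Changing the order of the measurements changes the family $(\Omega_\xi)_\xi$ by at most $CK$.*

(ii) *If $\hat\Phi$ is replaced by a subordinate interaction differing from it only on active bonds outside $g$, then $\eta_g$ and $T_g$ change by at most $C\sum_{h\neq g}\kappa(g,h)$.*

(iii) *For $b\in\hat A_{X\cup Y}$ one has $|\sum_\xi\Omega_\xi(b)-\Omega(b)|\le CK\|b\|$.*

*Proof.* Call a bond *long* if its diameter is at least $r$, and *short* otherwise. For every finite set $S$, (2.4) gives
$$
\sum_{Z\text{ long}}\varphi(Z)G_t(S,Z)\le2\tau(r)|S|e^{vt},\qquad 
G_t(S,S')\le r^{-1/2}|S|e^{vt}\quad\text{if }\operatorname{dist}(S,S')\ge r.
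$$
The first bound deals with pairs of bonds one of which is long, and with the contribution of $X$ for long bonds.

A short active bond straddles exactly one boundary between cells, and this boundary determines its class. Such a bond is therefore at distance at least $r$ from $X$ and from every inequivalent short active bond. The second bound applies to these cases.

The second bound also deals with the contribution of $Y$, except for active bonds of diameter at least $D/2$. The total $\varphi$-weight of these is at most $2m^2\Delta\tau(D/2)\le Cm^2D^{-1/4}$.

Adding up, and using also the trivial bound, we find
$$
\sum_{g,h}c_t(g,h)\le Cm^6\min\{1,e^{vt}D^{-1/8}\}\le Cm^6e^tD^{-1/(8v)}\le Ce^tm^{-6}.
$$
Thus $K\le Cm^{-6}$.

Since $c_t$ increases with $t$, we have $c_t(g,h)\le2e^{2t}\kappa(g,h)$. Notice that $(1+|t|)e^{2|t|}f(t)$ is integrable, because $\pi>2$. Hence (2.4) gives
$$
\|[\tilde V_{g,s},\tilde V_{h,s'}]\|\le\iint f(t)f(t')\,c_{|t|+|t'|}(g,h)\,dt\,dt'\le C\kappa(g,h).
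$$
Using (3.2.i) twice we obtain $\|k^i_g\|\|k^j_h\|\|[k_g^i,k_h^j]\|\le C\kappa(g,h)$. Exchanging two consecutive measurements therefore costs at most $C\kappa(g,h)$. Any reordering is achieved by exchanging each pair at most once, which proves (i).

In the situation of (ii), Duhamel's formula and (2.4) show that $\alpha^s_t(V_g)$ changes by at most $2|t|\sum_hc_{|t|}(g,h)$. So (ii) follows from (3.2.ii).

Finally, (3.2.i) gives
$$
\Big\|\sum_ik_g^{i*}bk^i_g-b\Big\|\le\sum_i\|k^i_g\|\,\|[k^i_g,b]\|\le C\kappa(g,*)\|b\|,
$$
and (iii) follows by telescoping. $\square$

**4.3. Lemma.** *For every $I\in\mathcal I$,*
$$
\sum_{\xi:\ I\text{ isolated}}\|\Omega_\xi\circ\theta_I-\Omega_\xi\|\le CK .
$$

*Proof.* By (4.2.i) we may suppose that the classes $g_1,\dots,g_p$ crossing $I$ are measured first. When all of these outcomes are zero, the resulting functional is $(\eta_{g_p}\cdots\eta_{g_1})\cdot\Omega$.

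Replace each $\eta_{g_i}$ by the operator built from the interaction in which $g_1,\dots,g_{i-1}$ have already been deleted. By (4.2.ii) this costs at most $CK$. By (3.1) it yields a KMS functional $\psi$, of norm at most one, for the interaction in which every bond crossing $I$ has been deleted.

For $b\ge0$ in $\hat A_{\mathbf Z\setminus I}$, the functional $a\mapsto\psi(ab)$ satisfies the KMS condition on the matrix algebra $\hat A_I$. It is thus a multiple of the Gibbs state of $H_I(\hat\Phi)$, and so $\psi\circ\theta_I=\psi$.

If $g$ is one of the remaining classes then $\theta_I(V_g)=V_g$. Therefore the conjugate of $T_g$ by $\theta_I$ is the measurement built from the interaction $\theta_I\circ\hat\Phi$. This interaction is subordinate, and differs from $\hat\Phi$ only on bonds crossing $I$. By (4.2.ii), the composition of the remaining measurements commutes with $\theta_I$ up to an error $CK$. $\square$

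We can now put these pieces together. Write $\omega_X$ for the restriction of $\omega$ to $A_X$.

**4.4. Theorem.** *Let $\Phi$ be sublogarithmic and let $\omega$ be a KMS state for it. If $X$ is finite and $\operatorname{dist}(X,Y)\ge D\geq 1$, then*
$$
\|\omega_{X\cup Y}-\omega_X\otimes\omega_Y\|\le C|X|D^{-c}.
$$

*Proof.* The left hand side is at most $2$. We may therefore assume that $D$ is large and that $X$ and $Y$ are as above.

The union of two intersecting isolated intervals is isolated. So for each good $\xi$ the set $X$ is covered by *disjoint* isolated members of $\mathcal I$. Let $\theta^\xi$ be the product of the corresponding $\theta_I$. It agrees with $\theta_X$ on $\hat A_{X\cup Y}$, and by (4.3)
$$
\sum_{\xi\text{ good}}\|\Omega_\xi\circ\theta^\xi-\Omega_\xi\|\le C|\mathcal I|K\le Cm^{-2}.
$$
Together with (4.1) and (4.2.iii) this gives
$$
|\Omega(b)-\Omega(\theta_X(b))|\le Cm^{-1/2}\|b\|,\qquad b\in\hat A_{X\cup Y}.
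$$
For $b=a\otimes1$ the left hand side is $|\omega(a)-(\omega_X\otimes\omega_Y)(a)|$. $\square$

**4.5. Theorem.** *A sublogarithmic interaction has exactly one KMS state $\omega_\beta$ at each inverse temperature $\beta>0$.*

*Proof.* Existence was recalled in Section 2. By (4.4), in every KMS state the correlation between a given local observable and the unit ball of $A_{\mathbf Z\setminus[-n,n]}$ tends uniformly to zero as $n\to\infty$. A state with this property is a factor state [BR, 2.6.10], and a factor KMS state is extreme among the KMS states [BR, 5.3.30]. A convex set consisting only of extreme points has at most one element. $\square$

In particular the finite-volume Gibbs states converge to $\omega_\beta$. Notice also that (4.4) applies to these Gibbs states themselves, with the same constants, since we may delete the terms of $\Phi$ not contained in a given interval.

## 5. From imaginary to real time

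Perturbation series involve correlations at imaginary times, where (2.4) is of no use. The next result moves all of these times to the real axis at once.

Let $\rho=e^{-H}$ be a density matrix on a finite-dimensional space and let $\sigma_t=\operatorname{Ad}e^{itH}$. For $0\le u_1\le\dots\le u_n\le1$ write
$$
\langle a_1,\dots,a_n\rangle=\operatorname{Tr}\big(\rho^{u_1}a_1\rho^{u_2-u_1}a_2\cdots a_n\rho^{1-u_n}\big).
$$
Given $u\in(0,1)$ different from all of the $u_i$, let $k$ be the number of indices with $u_i<u$, and put
$$
t_i=t_i(u)=\frac1\pi\log|2\sin\pi(u-u_i)|,
$$
$$
\langle a_1,\dots,a_n\rangle_u=\operatorname{Tr}\big(\rho\,\sigma_{t_{k+1}}(a_{k+1})\cdots\sigma_{t_n}(a_n)\,\sigma_{t_1}(a_1)\cdots\sigma_{t_k}(a_k)\big).
$$
The integral $\int_0^1e^{|t_i(u)|}du$ is a finite absolute constant. In particular it does not depend on $n$.

**5.1. Lemma.** *For any finite family of $n$-tuples $(a^j_1,\dots,a^j_n)$ and scalars $x_j$,*
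$$
\log\Big|\sum_jx_j\langle a^j_1,\dots,a^j_n\rangle\Big|\le\int_0^1\log\Big|\sum_jx_j\langle a^j_1,\dots,a^j_n\rangle_u\Big|\,du .
$$

*Proof.* For $|\zeta|<1$ put
$$
z_l(\zeta)=u_l+\frac1{\pi i}\log\big(1-\zeta e^{-2\pi iu_l}\big).
$$
Let $F(\zeta)$ be the sum on the left hand side with each $u_l$ replaced by $z_l(\zeta)$. The real parts of the $z_l$ are bounded, so $F$ is a bounded holomorphic function, and $F(0)$ is the sum we wish to estimate.

For $0<s<1$ one has $\log(1-e^{2\pi is})=\log(2\sin\pi s)+i\pi(s-\frac12)$. Therefore
$$
z_l(e^{2\pi iu})=\begin{cases}u-\frac12-it_l(u),&u_l<u,\\ u+\frac12-it_l(u),&u_l>u.\end{cases}
$$
By cyclicity of the trace, $F(e^{2\pi iu})$ is the sum on the right hand side. The statement is now Jensen's inequality for $F$. $\square$

The logarithm is essential, since it will allow us to average each factor of a product separately.

## 6. Cutting blocks in two

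A *block* will be an interval of length $\ell$, where $\ell$ is a multiple of $3$. To *cut* a block means to replace it by two independent copies. Operators near its left end then act on the first copy, and operators near its right end on the second. We wish to estimate the effect of many simultaneous cuts, and for this we need a norm which behaves well under tensor products.

**6.1. Definition.** Let $\Gamma$ be an $n$-linear form on a product of matrix algebras. Consider all ways of writing it as a finite sum
$$
\Gamma(a_1,\dots,a_n)=\sum_j\psi_j\big(\pi_{j1}(a_1)\cdots\pi_{jn}(a_n)\big),
$$
where the $\pi_{ji}$ are linear maps into a matrix algebra on which $\psi_j$ is a functional. We denote by $[\Gamma]$ the infimum of $\sum_j\|\psi_j\|\prod_i\|\pi_{ji}\|_{cb}$.

Clearly $[\,\cdot\,]$ is subadditive and dominates the usual norm. Trace norms and completely bounded norms are multiplicative under tensor products, so $[\Gamma\otimes\Gamma']\le[\Gamma][\Gamma']$.

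Let $B$ be a block. Denote by $\rho_B$, $\omega^B$ and $\sigma$ the Gibbs density, the Gibbs state and the dynamics of $H_B(\Phi)$. Let $S_1,\dots,S_n$ be possibly empty subsets of $B$, each labeled *left* or *right* and contained in the corresponding outer third of $B$. For real $t_i$ and $a_i\in A_{S_i}$ put
$$
\Gamma_B(a_1,\dots,a_n)=\omega^B\Big(\prod_i\sigma_{t_i}(a_i)\Big)-\omega^B\Big(\prod_{i\text{ left}}\sigma_{t_i}(a_i)\Big)\,\omega^B\Big(\prod_{i\text{ right}}\sigma_{t_i}(a_i)\Big),
$$
where all products are taken in the order of the indices.

**6.2. Lemma.** *One has $[\Gamma_B]\le C\ell^{-c}\sum_i|S_i|e^{|t_i|}$.*

*Proof.* We always have $[\Gamma_B]\le2$, and $\Gamma_B=0$ if all of the $S_i$ are empty. So we may take $\ell$ large. Let $c_0\le1$ be an exponent for which (4.4) holds, and put $s=\ell^{c_0/2}$.

Let $S_i^+$ be the $s$-neighborhood of $S_i$ in $B$. Let $\pi_i$ be the restriction of $\sigma_{t_i}$ to $A_{S_i}$, and let $\pi_i'$ be its composition with the normalized partial trace onto $A_{S_i^+}$. Both maps are unital and completely positive. The partial trace is an average of conjugations by unitaries of $A_{B\setminus S_i^+}$. Hence (2.4), applied with these unitaries in the role of $a$, gives
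$$
\|\pi_i-\pi_i'\|_{cb}\le2|S_i|\min\{1,e^{v|t_i|}s^{-1/2}\}\le2|S_i|e^{|t_i|}s^{-1/(2v)}.
$$

Each of the two terms of $\Gamma_B$ has the shape required in (6.1), the second one with the state $\omega^B\otimes\omega^B$. Replacing the $\pi_i$ by the $\pi_i'$, one at a time, therefore changes $\Gamma_B$ by at most $2\sum_i\|\pi_i-\pi_i'\|_{cb}$ in the norm $[\,\cdot\,]$.

Let $X$ and $Y$ be the unions of the left and of the right sets $S_i^+$, respectively. Their distance is at least $\ell/4$. After the replacement our form has become
$$
(\omega^B_{X\cup Y}-\omega^B_X\otimes\omega^B_Y)\big(\pi'_1(a_1)\cdots\pi'_n(a_n)\big).
$$
By (4.4) its norm $[\,\cdot\,]$ is at most $C(2s+1)\ell^{-c_0}\sum_i|S_i|$. $\square$

Now let $E$ be a finite family of disjoint blocks, each with labeled sets $S_{1,B},\dots,S_{n,B}$ as above. Let $\mathcal R$ be a further matrix algebra with an invertible density matrix $\rho_{\mathcal R}$. We use the notation of Section 5 for
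$$
\rho=\rho_{\mathcal R}\otimes\bigotimes_{B\in E}(\rho_B\otimes\rho_B).
$$
Take arbitrary elements $a_i\in\mathcal R\otimes\bigotimes_{B\in E}A_{S_{i,B}}$. For $E'\subseteq E$, let $a_i^{E'}$ denote $a_i$ acting on the system in which the blocks of $E\setminus E'$ are cut. Explicitly, $A_{S_{i,B}}$ acts on the second copy of $B$ if $B\notin E'$ and $S_{i,B}$ is labeled right, and on the first copy otherwise.

**6.3. Proposition.** *For all $0\le u_1\le\dots\le u_n\le1$,*
$$
\Big|\sum_{E'\subseteq E}(-1)^{|E\setminus E'|}\langle a_1^{E'},\dots,a_n^{E'}\rangle\Big|\le\prod_i\|a_i\|\prod_{B\in E}\Big(C\ell^{-c}\sum_i|S_{i,B}|\Big).
$$

*Proof.* Consider the same alternating sum with $\langle\,\cdot\,\rangle_u$ in place of $\langle\,\cdot\,\rangle$. Checking on elementary tensors, we see that it is the value of $\Gamma_{\mathcal R}\otimes\bigotimes_B\Gamma_B$ on a cyclic permutation of the $a_i$. Here the times are the $t_i(u)$, and $\Gamma_{\mathcal R}$ is the real-time correlation form of $\rho_{\mathcal R}$, which satisfies $[\Gamma_{\mathcal R}]\le1$.

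By (5.1) and (6.2), the logarithm of the left hand side is thus at most
$$
\sum_i\log\|a_i\|+\sum_{B\in E}\int_0^1\log\Big(C\ell^{-c}\sum_i|S_{i,B}|e^{|t_i(u)|}\Big)du .
$$
Concavity of the logarithm, applied for each $B$ separately, finishes the proof. $\square$

## 7. A polymer expansion

Given an interval $\Lambda$ and complex interactions $\Psi$ and $\Theta$, we will now study
$$
\mathcal Z_\Lambda(\Psi,\Theta)=\operatorname{Tr}\big(e^{-H_\Lambda(\Phi+\Psi)}e^{H_\Lambda(\Theta)}\big).
$$
Suppose that $\Lambda$ is divided into consecutive intervals $B_0,\dots,B_{N+1}$, with $N\ge1$. The intervals $B_1,\dots,B_N$ are blocks, while $B_0$ and $B_{N+1}$ have arbitrary lengths and may be empty. The place between $B_j$ and $B_{j+1}$ will be called the *joint* $j$. Write $W=W(\ell)$.

Let $K_j=H_{B_j}(\Phi)$. Let $V_j$ be the sum of the terms of $\Phi$ of diameter less than $\ell/3$ which are contained in $\Lambda$ and meet both $B_j$ and $B_{j+1}$. We add real constants, first to the $K_j$ and then to the $V_j$, so that
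$$
\operatorname{Tr}_{B_j}e^{-K_j}=1,\qquad \operatorname{Tr}_{B_j\cup B_{j+1}}e^{-K_j-K_{j+1}-V_j}=1 .
$$
This multiplies $\mathcal Z_\Lambda$ by a positive number independent of $\Psi$ and $\Theta$, which we ignore. The constant added to $V_j$ has modulus at most $W$, and we count it as a term with empty support. By (2.2), the norms of the terms of $V_j$, weighted by $e^{\gamma|Z|}$, then add up to at most $2W$.

Let $\mathcal U$ list, as separate entries, all remaining terms of $\Phi$ and all terms of $\Psi$ and $\Theta$ inside $\Lambda$. For $e\in\mathcal U$, let $U_e$ be the corresponding operator and let $n(e)$ be the number of intervals $B_j$ met by its bond. For $F\subseteq\mathcal U$, let $T(F)$ be the set of blocks met by the bonds of $F$.

Given a set of blocks $T\supseteq T(F)$, define $\mathcal Z(T,F)$ by making two changes in $\mathcal Z_\Lambda$. First, the entries of $\mathcal U\setminus F$ are deleted. Second, every block $B_j\notin T$ is cut: both copies carry $K_j$, while $V_{j-1}$ acts on the first copy and $V_j$ on the second.

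For a set $E$ of blocks disjoint from $T$, put
$$
w(T,F,E)=\sum_{F'\subseteq F}\ \sum_{E'\subseteq E}(-1)^{|F\setminus F'|+|E\setminus E'|}\,\mathcal Z(T\cup E',F').
$$
By Möbius inversion, first in $E$ and then in $F$,
$$
\mathcal Z_\Lambda=\sum_{F\subseteq\mathcal U}\ \sum_{E\cap T(F)=\emptyset}w(T(F),F,E). \tag{7.1}
$$

**7.2. Lemma.** *With $\varepsilon=C\ell^{-c}e^{8W(\ell)}$ one has*
$$
|w(T,F,E)|\le(1+\varepsilon)^{|T|}\,\varepsilon^{|E|}\prod_{e\in F}\big(e^{\|U_e\|}-1\big).
$$

Since $\Phi$ is sublogarithmic, $\varepsilon$ tends to zero as $\ell\to\infty$.

*Proof.* We double all blocks outside $T$. For a block in $E'$ the second copy is idle and contributes a factor $1$.

Let $J$ be the set of joints adjacent to blocks of $E$, so that $|J|\le2|E|$. Let $H_0$ be the sum of all copies of the $K_j$ and of the $V_j$ with $j\notin J$. It does not depend on $E'$ or $F'$, and its Gibbs density has the form required in (6.3). Moreover
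$$
\operatorname{Tr}e^{-H_0}\le e^{4W|E|}\mathcal Z(T,\emptyset).
$$

Expand the first exponential in $\mathcal Z(T\cup E',F')$ in a Dyson series around $H_0$. Expand the second one in a power series, placing its factors at the time $u=1$. Each resulting term is, up to sign, $\operatorname{Tr}e^{-H_0}$ times a correlation $\langle a^{E'}_1,\dots,a^{E'}_n\rangle$. Here each $a_i$ is either an operator $U_e$ or a single term, on a set $Z_i$, of some $V_j$ with $j\in J$.

The alternating sum over $F'$ retains precisely the terms in which every $e\in F$ occurs. To the alternating sum over $E'$ we apply (6.3). Indeed, the $U_e$ do not act on the blocks of $E$, and each $Z_i$ meets a block only within one of its outer thirds. Furthermore
$$
\prod_{B\in E}\sum_i|Z_i\cap B|\le\gamma^{-|E|}\prod_ie^{\gamma|Z_i|}.
$$
We may now sum both series absolutely. The $V_j$ contribute at most $e^{2W|J|}$, and each $e\in F$ contributes $e^{\|U_e\|}-1$. Therefore
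$$
|w(T,F,E)|\le\mathcal Z(T,\emptyset)\,\varepsilon^{|E|}\prod_{e\in F}\big(e^{\|U_e\|}-1\big).
$$

For $F=\emptyset$ and $E=\{B\}$ this implies $\mathcal Z(T\cup\{B\},\emptyset)\le(1+\varepsilon)\mathcal Z(T,\emptyset)$. Our normalization gives $\mathcal Z(\emptyset,\emptyset)=1$, and so $\mathcal Z(T,\emptyset)\le(1+\varepsilon)^{|T|}$. $\square$

By an *element* we will mean a block or an entry of $\mathcal U$. Its *footprint* $\partial e$ is the set of joints adjacent to the intervals $B_j$ which it meets. Two elements are *linked* if their footprints intersect. A *polymer* is a nonempty connected set of elements $P=F\cup E$ with $E\cap T(F)=\emptyset$. Its footprint $\partial P$ is the union of those of its elements, and its weight is $w(P)=w(T(F),F,E)$.

Decompose a pair $(F,E)$ in (7.1) into its connected components. Assign each copy of a cut block, and each of $B_0$ and $B_{N+1}$, to the joint through which it interacts. Assign each uncut block to its two joints. In every $\mathcal Z(T(F)\cup E',F')$ the system then splits as a tensor product, with one factor for each component and one for each joint outside all footprints. Factors of the second kind contribute $1$. The weights thus multiply, and (7.1) becomes
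$$
\mathcal Z_\Lambda=\sum_{\{P_1,\dots,P_q\}}w(P_1)\cdots w(P_q),
$$
where the sum ranges over families of polymers with pairwise disjoint footprints.

We will use the theorem of Kotecký and Preiss [KP] in the following form. Suppose that $a>0$, that $d(P)\ge0$, and that for every joint $j$
$$
\sum_{P:\ j\in\partial P}|w(P)|e^{a|\partial P|+d(P)}\le a .
$$
Then $\mathcal Z_\Lambda=\exp\sum_{\mathcal C}\phi(\mathcal C)$. The sum is over *clusters*, that is, sets of polymers connected through intersections of footprints. Each $\phi(\mathcal C)$ depends only on the weights of the polymers in $\mathcal C$, and does so holomorphically. Finally, with $d(\mathcal C)=\sum_{P\in\mathcal C}d(P)$, one has for every $j$ that
$$
\sum_{\mathcal C:\ j\in\partial\mathcal C}|\phi(\mathcal C)|e^{d(\mathcal C)}\le a. \tag{7.3}
$$

**7.4. Proposition.** *Let $d$ be a nonnegative function on elements, extended additively to polymers. Suppose that $1+\varepsilon\le e^{\gamma/2}$ and that, for every joint $j$,*
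$$
\sum_{B:\ j\in\partial B}\varepsilon\, e^{\gamma/2+d(B)}+\sum_{e\in\mathcal U:\ j\in\partial e}2\|U_e\|\,e^{\gamma n(e)+d(e)}\le\frac\gamma8 .
$$
*Then $\mathcal Z_\Lambda\neq0$, and the above expansion holds with $a=\gamma/8$.*

*Proof.* Put
$$
y(B)=\varepsilon e^{2a+d(B)},\qquad y(e)=2\|U_e\|e^{\gamma n(e)/2+a|\partial e|+d(e)}\quad(e\in\mathcal U).
$$
The hypothesis implies $\|U_e\|\le1$. So (7.2) gives $|w(P)|e^{a|\partial P|+d(P)}\le\prod_{e\in P}y(e)$. Since $|\partial e|\le2n(e)$, the hypothesis also implies that
$$
\sum_{e:\ j\in\partial e}y(e)e^{a|\partial e|}\le a, \tag{$\dagger$}
$$
where $e$ now ranges over all elements.

Let $S_k(e)$ be the sum of $\prod y$ over the connected sets of at most $k$ elements containing $e$. Removing $e$ from such a set leaves components each of which contains an element linked to $e$. Hence
$$
S_{k+1}(e)\le y(e)\exp\sum_{e'\text{ linked to }e}S_k(e').
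$$
By induction and $(\dagger)$ we get $S_k(e)\le y(e)e^{a|\partial e|}$ for all $k$. One more application of $(\dagger)$ gives the condition of Kotecký and Preiss. $\square$

## 8. Analyticity

We are now in a position to prove our main results.

**8.1. Theorem.** *Let $\Phi$ be sublogarithmic and let $\beta>0$. There are $\delta,C>0$ such that, for every finite interval $\Lambda$ and all complex interactions with $\|\Psi\|,\|\Theta\|<\delta$,*
$$
\mathcal Z_\Lambda(\Psi,\Theta)=\operatorname{Tr}\big(e^{-H_\Lambda(\beta\Phi+\Psi)}e^{H_\Lambda(\Theta)}\big)\ne0 .
$$
*The holomorphic logarithm of $\mathcal Z_\Lambda(\Psi,\Theta)/\mathcal Z_\Lambda(0,0)$ vanishing at the origin is bounded by $C|\Lambda|$. Moreover, for $X\subseteq\Lambda$ and $b\in A_X$,*
$$
\left|\frac{\operatorname{Tr}\big(e^{-H_\Lambda(\beta\Phi+\Psi)}b\big)}{\operatorname{Tr}e^{-H_\Lambda(\beta\Phi+\Psi)}}\right|\le Ce^{\gamma|X|}\|b\| .
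$$

*Proof.* Take $\beta=1$. Delete all terms not contained in $\Lambda$ and add fewer than $\ell$ free sites. We may then suppose that $\Lambda$ is a union of blocks, with $B_0=B_{N+1}=\emptyset$.

An entry of $\mathcal U$ with $j$ in its footprint meets one of the at most $2\ell$ sites of $B_j\cup B_{j+1}$. If it is a term of $\Phi$, its diameter is at least $\ell/3$. With $d=0$, the sum in (7.4) is therefore at most
$$
4\varepsilon+4\ell\,\tau(\ell/3)+8\ell\delta .
$$
By (2.3) there are arbitrarily large $\ell$ for which the second term is as small as we like, and the first term tends to zero. We fix a suitable $\ell$, and then $\delta$, so that (7.4) applies. Summing (7.3) over the joints gives the first two assertions.

For the last one, let $\Theta$ have the single term $sb$ on $X$, where $|s|<\delta e^{-\gamma|X|}/\|b\|$. The ratio to be estimated is the derivative of $\log\mathcal Z_\Lambda$ at $s=0$. Fix a joint in the footprint of this term. It lies in the footprint of every cluster depending on $s$, so by (7.3) these clusters contribute at most $\gamma/8$ in total. Cauchy's estimate concludes the proof. $\square$

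**8.2. Theorem.** *Let $\Phi$ be sublogarithmic, and let $\omega_\beta$ be its unique KMS state at inverse temperature $\beta$.*

(i) *For every local observable $b$, the function $\beta\mapsto\omega_\beta(b)$ is real analytic on $(0,\infty)$. More generally, the expectation of $b$ is real analytic along every finite-dimensional linear family of sublogarithmic interactions.*

(ii) *Suppose that $\Phi$ is translation invariant. For every $\beta>0$, the pressure*
$$
p(\Psi)=\lim_{|\Lambda|\to\infty}|\Lambda|^{-1}\log\operatorname{Tr}e^{-H_\Lambda(\Psi)}
$$
*extends holomorphically to a ball around $\beta\Phi$ in the Banach space of translation invariant complex interactions of finite norm. In particular $\beta\mapsto p(\beta\Phi)$ is real analytic on $(0,\infty)$.*

*Proof.* In (i) we choose a $\gamma$ which works for the whole family. By (8.1), the finite-volume expectations of $b$ are holomorphic and uniformly bounded in a fixed complex neighborhood of any given real parameter. For real parameters they converge, by (4.5). Vitali's Theorem gives (i).

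The limit in (ii) exists for self-adjoint interactions of finite norm [BR, Section 6.2.4]. By (8.1) the finite-volume pressures are holomorphic and uniformly bounded on the ball of radius $\delta$ around $\beta\Phi$. Apply Vitali's Theorem on the complex lines $\beta\Phi+\Psi_1+z\Psi_2$, with $\Psi_1,\Psi_2$ self-adjoint. It shows that they converge on the whole ball, and a bounded pointwise limit of holomorphic functions is holomorphic. $\square$

## 9. Hölder potentials

When the interaction decays exponentially, the expansion of Section 7 improves the power law in (4.4) to an exponential bound on covariances.

**9.1. Theorem.** *Let $\Phi$ be a self-adjoint interaction such that*
$$
\sup_x\sum_{Z\ni x}e^{\mu_0\operatorname{diam}Z}\|\Phi(Z)\|<\infty
$$
*for some $\mu_0>0$. Then $\Phi$ is sublogarithmic, and for every $\beta>0$ there are $C,\ell>0$ such that*
$$
|\omega_\beta(ab)-\omega_\beta(a)\omega_\beta(b)|\le Ce^{-r/\ell}\|a\|\,\|b\|
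$$
*for all $x\in\mathbf Z$, $r\ge1$, $a\in A_{(-\infty,x]}$ and $b\in A_{[x+r,\infty)}$.*

*Proof.* Since $|Z|\le1+\operatorname{diam}Z$, for small $\gamma$ and $\mu>0$ we have $\tau(s)\le Ce^{-2\mu s}$. In particular $W$ is bounded.

Take $\beta=1$ and $x=0$, and let $a$ and $b$ be local and of norm one. The block length $\ell\ge1/\mu$ will be chosen below, and we may assume that $N=\lfloor(r-1)/\ell\rfloor\ge1$. For large $M$ we apply Section 7 with
$$
\Lambda=[-M,M],\qquad B_0=[-M,0],\qquad B_{N+1}=(N\ell,M].
$$
Let $\Psi=0$, and let $\Theta$ consist of the term $sa$ on $B_0$ and the term $tb$ on $B_{N+1}$.

Put $d(e)=\operatorname{diam}\partial e$. For a block we have $d=1$. For each of the two terms of $\Theta$ we have $d=0$ and $n(e)=1$. For a term of $\Phi$ on a bond $Z$ we have $d\le2+\mu\operatorname{diam}Z$.

A term of $\Phi$ belonging to $\mathcal U$, with $j$ in its footprint, crosses $B_j$ or $B_{j+1}$ and has diameter at least $\ell/3$. Arguing as for (2.2), we see that the sum in (7.4) is at most
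$$
C\varepsilon+C\sum_{k\ge1}e^{-\mu\max\{k,\ell/3\}}+C(|s|+|t|).
$$
So (7.4) applies for a suitable $\ell$ and for $|s|,|t|\le\delta$, where $\ell$ and $\delta$ do not depend on $r$, $M$, $a$ or $b$.

The covariance of $a$ and $b$ in the Gibbs state of $\Lambda$ is $\partial_s\partial_t\log\mathcal Z_\Lambda$ at the origin. A cluster depending on both $s$ and $t$ has the joints $0$ and $N$ in its footprint, whence $d(\mathcal C)\ge N$. By (7.3) and Cauchy's estimate the covariance is at most $\delta^{-2}e^{-N}$ in modulus. It remains to let $M\to\infty$ and to use the density of local observables. $\square$

Let us now return to the setting of [EL]. Let $S$ be the shift endomorphism of the UHF algebra $A_{[0,\infty)}$. Call an element $h$ of this algebra *Hölder* if its distance to $A_{[0,k]}$ decays exponentially in $k$.

**9.2. Corollary.** *Let $h$ be a self-adjoint Hölder element, and let*
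$$
\sigma_t=\lim_{n\to\infty}\operatorname{Ad}\exp\Big(it\sum_{j<n}S^j(h)\Big).
$$
*For every $\beta>0$ there is exactly one $(\sigma,\beta)$-KMS state. Its correlations decay exponentially, and its values on local observables are real analytic in $\beta$.*

*Proof.* Write $h=\sum_kh_k$, where $h_k\in A_{[0,k]}$ is self-adjoint and exponentially small. Put $\Phi([j,j+k])=S^j(h_k)$ for $j\ge0$, and let all other terms vanish. This interaction satisfies the hypothesis of (9.1). It generates $\sigma$ on $A_{[0,\infty)}$ and the trivial dynamics on the negative sites. Tensoring a $(\sigma,\beta)$-KMS state with the trace on those sites gives a KMS state for $\Phi$, and restriction goes the other way. Now apply (4.5), (8.2) and (9.1). $\square$

The gauge actions of [EL, Section 9] for the full shift and a positive Hölder function $H$ correspond to the diagonal elements $h=\log H$.

## 10. Phase transitions

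We close by checking that the growth condition in (2.1) is sharp. Take $d=2$, let $\sigma^z_x$ be the diagonal Pauli matrix at the site $x$, and consider
$$
\Phi(\{x,y\})=-\frac{\sigma^z_x\sigma^z_y}{|x-y|^{2}} .
$$
Here $\tau(r)$ is of order $1/r$, so $W(L)$ is of order $\log L$. Fröhlich and Spencer [FS] proved that this model has a spontaneous magnetization at low temperature, as Dyson [Dy] had done for exponents between $1$ and $2$.

It then has two distinct Gibbs measures. Composing them with the conditional expectation onto the diagonal gives two distinct KMS states. Moreover the pressure is not differentiable with respect to an external field at zero. So Theorems (4.5), (8.1) and (8.2) all fail if $o(\log L)$ is replaced by $O(\log L)$.

On the other hand, multiply these couplings by any function of $|x-y|$ tending to zero, however slowly. By (4.5) and (8.2) the transition disappears at every positive temperature. This remains so if the couplings are replaced by arbitrary non-commuting pair terms of the same size, and if any bounded finite range interaction is added.
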